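\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\F}{\mathtt F}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Pinning model at finite disorder]{Pinning model at finite disorder:
the threshold of relevance and its fixed point}
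\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the pinning model with i.i.d.\ Gaussian disorder and return
exponent $\alpha<1/2$. In this range weak disorder is irrelevant, as the
Harris criterion predicts, while strong disorder shifts the critical point.
We determine the disorder strength $\beta_c$ at which the change occurs, for
$\alpha$ close to $1/2$ and a class of return laws containing the pure power
laws. It equals the explicit value $\beta_2$ at which the second moment of
the partition function becomes unbounded.

There are three regimes. Below $\beta_2$ the disorder averages out on large
scales. Above $\beta_2$ the critical point is shifted by an amount of order
$(\beta-\beta_2)^{\alpha/(1-2\alpha)}$. At $\beta_2$ the critical point and
exponent are the annealed ones, but the rescaled partition functions converge
to a non-degenerate, scale covariant random measure whose law depends only on
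$\alpha$. We also obtain directed polymers with long-range steps for which
$0<\beta_c=\beta_2$, in contrast with the nearest-neighbor model.
\end{abstract}

\maketitle

\section{Introduction}

A central question about disordered systems is how much quenched randomness a
critical point can tolerate. The Harris criterion \cite{Harris} answers its
infinitesimal version. In dimension $d$, weak disorder should leave the
critical behavior unchanged if the correlation length exponent of the pure
system satisfies $d\nu>2$, and should change it if $d\nu<2$. The criterion is
silent about disorder of finite strength. If weak disorder is irrelevant and
strong disorder is not, there is a threshold in between, and the
renormalization group suggests that it is governed by an unstable fixed point
at which randomness persists on all scales. Our aim is to locate this
threshold, and to construct this fixed point, for the \emph{disordered pinning
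model} \cite{G1,G2}.

In this model a renewal process with inter-arrival law
$K(n)\approx n^{-1-\alpha}$ collects at each of its points a random reward of
variance $\beta^2$. Tuning the mean reward produces a localization transition,
with pure exponent $\nu=1/\alpha$ when $\alpha<1$. Here the Harris criterion is
a theorem. For $\alpha>1/2$, any amount of disorder changes the exponent
\cite{GT} and moves the critical point away from the annealed one
\cite{AZ,DGLT}. The shift also occurs for $\alpha=1/2$ \cite{GLT08,BL}. For
$\alpha<1/2$ and small $\beta$, the quenched and annealed models have the same
critical point and exponent \cite{A,T1,L}.

The same picture holds on the diamond hierarchical lattice \cite{DHV,GLT07},
and Berger and Toninelli \cite{BT} showed that it persists there for Gaussian
disorder with fast decaying correlations. Their irrelevance theorem, like the
earlier ones, rests on a second moment estimate and holds for $\beta$ below
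some $\beta_0$. The hierarchical model also hints at what lies beyond. For
independent disorder and lattice parameter $B$, the variance of the partition
function at the annealed critical point evolves by $x\mapsto(2x+x^2)/B^2$. In
the irrelevant case $B>\sqrt2$ this map has the unstable fixed point $B^2-2$,
which is small close to marginality. Random fixed points near marginality were
studied on such lattices by formal expansions in \cite{DG,CD}.

For the non-hierarchical model with $0<\alpha<1/2$, let $\beta_c$ be the
disorder strength beyond which the quenched and annealed critical points
differ. For Gaussian disorder it is finite \cite{T2}. It is at least $\beta_2$,
the value at which the second moment of the partition function at the annealed
critical point becomes unbounded \cite{L,CdH}. Cheliotis and den Hollander
\cite{CdH} gave a variational characterization of $\beta_c$, leaving open
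whether this bound is sharp. To our knowledge, $\beta_c$ has not been
determined for any such $K$.

Related models suggest that the bound should not be sharp. For the
nearest-neighbor directed polymer in $d\ge3$ one has $\beta_c>\beta_2$
\cite{BGH,BS1,BS2,BT10}, and weak disorder still holds at $\beta_c$
\cite{JL1}. For more general walks, the last property is obtained in \cite{JL2}
under the proviso $\beta_c>\beta_2$. For pinning, size-biasing leads to a
renewal pinned on a quenched renewal. In that model Alexander and Berger
\cite{AB} proved a gap between critical points in a range which, for two copies
of the same renewal, reads $\alpha<2/5$. They gave evidence that the gap extends
to all $\alpha<1/2$.

We show that nevertheless $\beta_c=\beta_2$ when $\alpha$ is close to $1/2$,
and we find the exact order of the shift above the threshold
(Theorem~\ref{th:main}). At the threshold the partition functions have a
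universal random scaling limit (Theorem~\ref{th:limit}), which is the announced
fixed point. The continuum pinning model for $\alpha>1/2$ \cite{CSZ16} and the
critical objects of the marginal case \cite{CSZ23,WY} arise when the disorder is
sent to zero with the lattice spacing, and they carry a length scale. Here the
disorder strength is fixed and the limit has no length scale. The equality
$\beta_c=\beta_2$ also holds for directed polymers with long-range steps close
to marginality (Theorem~\ref{th:dp}).

The first ingredient of the proof is that, although two replicas are critical
at $\beta_2$, three or four replicas do not bind. We prove this with the
expansion in stretches of pair collisions developed for two-dimensional
polymers in \cite{CSZ19,CZ}. The second ingredient is a change of measure. We
split the disorder into a critical part and an excess, and we test the excess
against the contact profile produced by the critical part. Related uses of
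Gaussian splitting and of size-biasing appear for the stochastic heat flow in
\cite{CT,BCT}. The test is turned into a shift by the fractional moment and
coarse graining method of \cite{DGLT,T3,GLT08}. The scaling limit follows from
a Lindeberg exchange on blocks, in the spirit of \cite{CSZ23,Tsai}.

Let us point out the limits of these results. The disorder is Gaussian and
independent. The range of $\alpha$ is a small interval below $1/2$, which we
have not tried to optimize. Some hypothesis on $K$ is necessary: for every
$\alpha<1/2$ there are laws with $\beta_c>\beta_2$
(Proposition~\ref{pr:gap}).

The paper is organized as follows.

$\bullet$ Section~\ref{sec:model} introduces the model, and
Section~\ref{sec:results} contains the statements.

$\bullet$ In Section~\ref{sec:rep} we bound the moments up to order four at the
threshold.

$\bullet$ Section~\ref{sec:irr} gives lower bounds on the free energy, and
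Section~\ref{sec:rel} proves the shift for $\beta>\beta_2$.

$\bullet$ In Section~\ref{sec:limit} we construct the scaling limit, and in
Section~\ref{sec:strong} we prove that the partition function vanishes at the
threshold, for pinning and for directed polymers. Elementary renewal estimates
are collected in the Appendix.

\section{Model and preliminaries}\label{sec:model}

\subsection{The disordered pinning model}
Let $\tau\subset\mathbb Z$ be a renewal process. Its law is $\bP_y$ when it
starts at $y$, and $\bP:=\bP_0$. We set $\delta_n:=\ind_{\{n\in\tau\}}$. The
inter-arrival law $K$ on $\mathbb N=\{1,2,\dots\}$ satisfies
\begin{equation}\label{eq:K}
K(n)>0,\qquad\sum_{n\ge1}K(n)=1,\qquad K(n)\sim c_K\,n^{-1-\alpha},
\qquad 0<\alpha<1/2.
\end{equation}
We write $\bar K(n):=\sum_{m>n}K(m)$ and
\[
\eps:=1-2\alpha .
\]
Let $(\omega_n)$ be i.i.d.\ standard Gaussian variables, with law $\bbP$. The
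partition function and the free energy are
\[
Z_{N,h}:=\bE\Big[\exp\Big(\sum_{n=1}^N
\big(\beta\omega_n-\tfrac{\beta^2}2+h\big)\delta_n\Big)\Big],
\qquad
\F(\beta,h):=\lim_{N\to\infty}\frac1N\log Z_{N,h}.
\]
We use the following standard facts \cite{G1}. The limit exists almost surely
and in $L^1$. It is deterministic, non-negative and non-decreasing in $h$. The
pure free energy $\F(0,h)$ vanishes for $h\le0$, and
$\F(0,h)\asymp h^{1/\alpha}$ for $h\in(0,1]$.

With our normalization the annealed free energy is $\F(0,h)$, so the annealed
critical point is $0$. Jensen's inequality, applied to an independent Gaussian
component of the disorder, shows that $\F$ is non-increasing in $\beta\ge0$.
Hence the quenched critical point $h_c(\beta):=\inf\{h:\F(\beta,h)>0\}$ is
non-negative and non-decreasing. We define
\[
\beta_c:=\sup\{\beta\ge0:h_c(\beta)=0\}.
\]

Unless stated otherwise, the positive constants $c,C$ may depend on $K$, but not
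on $\beta$, $h$ or the length scales. They may change from line to line.

\subsection{The second moment threshold}
Doney's theorem \cite[Theorem B]{Doney} states that if a positive probability
$\mu$ on $\mathbb N$ satisfies $\mu(n)\sim c\,n^{-1-a}$ with $a\in(0,1)$, then
$\sum_{k\ge0}\mu^{*k}(n)\sim\frac{a\sin(\pi a)}{\pi c}\,n^{a-1}$. Thus
$u(n):=\bP(n\in\tau)\sim c_u n^{\alpha-1}$ for some $c_u>0$. We let $A=A(K)\ge1$
be the smallest constant such that
\begin{equation}\label{eq:A}
A^{-1}w(n)\le u(n)\le A\,w(n)\quad\text{for all }n\ge0,
\qquad w(n):=(n+1)^{\alpha-1}.
\end{equation}
Set
\[
\Sigma:=\sum_{n\ge1}u(n)^2<\infty,\qquad \sigma^2:=e^{\beta^2}-1,
\qquad z:=\sigma^2\Sigma .
\]
The second moment threshold is the value of $\beta$ for which $z=1$:
\begin{equation}\label{eq:beta2}
\beta_2:=\sqrt{\log(1+1/\Sigma)},\qquad \sigma_2^2:=1/\Sigma .
\end{equation}
Let $q(n):=u(n)^2/\Sigma$, which is a probability on $\mathbb N$, and put
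\[
v_z:=\sum_{k\ge0}z^kq^{*k},\qquad v:=v_1,\qquad V(m):=\sum_{0\le r\le m}v(r).
\]
Doney's theorem, applied to $q$, gives
\begin{equation}\label{eq:v}
c_u^2\sigma_2^2\,v(n)\sim c_\alpha n^{-2\alpha},
\qquad c_\alpha:=\eps\sin(\pi\eps)/\pi .
\end{equation}
On the scale $\ell\in\mathbb N$, the system behaves as at the threshold up to
\[
z_\ell:=1+\tfrac14A^{-4}(\ell+1)^{-\eps}.
\]
More precisely, Lemma~\ref{lem:two} shows that for $z\le z_\ell$
\begin{equation}\label{eq:window}
\sigma^2\le4A^2\eps\qquad\text{and}\qquad
\sum_{0\le r\le m\wedge\ell}v_z(r)\le4A^4(m+1)^\eps\quad\text{for all }m\ge0 .
\end{equation}
It also shows that $V(m)\asymp(m+1)^\eps$.

\subsection{Polynomial expansion}
Let $\xi_n:=e^{\beta\omega_n-\beta^2/2}-1$, so that
$Z_{N,0}=\bE[\prod_{n=1}^N(1+\xi_n\delta_n)]$. For $S=\{x_1<\dots<x_k\}$ put
\[
\xi_S:=\prod_{i=1}^k\xi_{x_i},\qquad u(S):=\prod_{i=2}^ku(x_i-x_{i-1}).
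\]
Then $\bP_y(S\subset\tau)=u(x_1-y)u(S)$ for $y\le x_1$. Sums over $S$ run over
non-empty sets. The variables $\xi_S$ are centered and orthogonal, and
\begin{equation}\label{eq:L2}
\sum_{S:\,\min S=x,\ \max S=y}u(S)^2\,\bbE[\xi_S^2]=\sigma^2v_z(y-x).
\end{equation}
In particular, $\sup_N\bbE[Z_{N,0}^2]<\infty$ if and only if $\beta<\beta_2$.

From $\bbE[(1+\xi_n)^k]=(1+\sigma^2)^{k(k-1)/2}$ one computes
\begin{equation}\label{eq:pos}
\bbE[\xi_n^3]\ge0,\qquad\bbE[\xi_n^4]\ge3\sigma^4 .
\end{equation}
All joint moments of up to four variables $\xi_S$ are therefore non-negative.
Consequently, if $|a|\le a'$ and $|a_S|\le a_S'$ for all $S$, then
\begin{equation}\label{eq:compare}
\bbE\Big[\Big(a+\sum_Sa_S\xi_S\Big)^4\Big]\le
\bbE\Big[\Big(a'+\sum_Sa'_S\xi_S\Big)^4\Big].
\end{equation}

\section{Main results}\label{sec:results}

Our hypothesis is
\begin{equation}\label{eq:H}
1-2\alpha\le c_0A^{-8},\tag{H}
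\end{equation}
where $c_0\in(0,1/20]$ is an absolute constant, fixed in
Proposition~\ref{pr:mom}. If $A$ stays bounded along a family of laws, then
\eqref{eq:H} holds for all $\alpha$ in some interval $(\alpha_0,1/2)$. By
Lemma~\ref{lem:ex}, this is the case for the pure power laws
$K(n)=n^{-1-\alpha}/\zeta(1+\alpha)$. It is also the case for the laws with
$\sum_nK(n)s^n=1-(1-s)^\alpha$, which at $\alpha=1/2$ describe the returns of
the simple random walk.

\begin{theorem}\label{th:main}
Assume \eqref{eq:H}. Then $h_c(\beta)=0$ if and only if $\beta\le\beta_2$. In
particular
\[
\beta_c=\beta_2 .
\]
Moreover, there is a constant $C$ with the following properties.
\begin{itemize}
\item If $\beta_2<\beta\le\beta_2+1/C$, then
\begin{equation}\label{eq:shift}
C^{-1}(\beta-\beta_2)^{\frac\alpha{1-2\alpha}}\le h_c(\beta)\le
C\,(\beta-\beta_2)^{\frac\alpha{1-2\alpha}} .
\end{equation}
\item If $0\le\beta\le\beta_2+1/C$ and
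$C(\beta-\beta_2)_+^{\alpha/(1-2\alpha)}\le h\le1$, then
\begin{equation}\label{eq:F}
C^{-1}h^{1/\alpha}\le\F(\beta,h)\le C\,h^{1/\alpha}.
\end{equation}
\end{itemize}
\end{theorem}

The main point is the lower bound in \eqref{eq:shift}; irrelevance for
$\beta<\beta_2$ was known. For the second family of laws above, the threshold
has the closed form
\begin{equation}\label{eq:closed}
\beta_c^2=-\log\Big(1-\frac{\Gamma(1-\alpha)^2}{\Gamma(1-2\alpha)}\Big).
\end{equation}

By \eqref{eq:F}, the free energy exponent at $\beta_c$ is still the pure one.
The partition functions, however, behave differently. Consider their
point-to-point version at the annealed critical point,
\[
Z^{\rm c}_{x,y}:=\bE_x\Big[\delta_y\prod_{x<n<y}(1+\xi_n\delta_n)\Big].
\]
Define a random measure $\cM_\ell$ on $D:=\{(s,t):0<s<t\}$ by
\[
\cM_\ell(\Phi):=\frac1{c_u\ell^{1+\alpha}}\sum_{0<x<y}
\Phi\Big(\frac x\ell,\frac y\ell\Big)Z^{\rm c}_{x,y},\qquad\Phi\in C_c(D).
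\]
Measures on $D$ are given the vague topology. We set
\[
\hat\Phi(s,t):=\int_0^s\!\!\int_t^\infty\Phi(s',t')\,
(s-s')^{\alpha-1}(t'-t)^{\alpha-1}\dd t'\dd s'.
\]

\begin{theorem}\label{th:limit}
Assume \eqref{eq:H}, fix $\beta$, and let $\ell\to\infty$.
\begin{itemize}
\item If $\beta<\beta_2$, then $\cM_\ell\to(t-s)^{\alpha-1}\dd s\dd t$ in
probability.
\item If $\beta>\beta_2$, then $\cM_\ell\to0$ in probability.
\item If $\beta=\beta_2$, then $\cM_\ell$ converges in law to a random measure
$\cM$, whose law depends on $K$ only through $\alpha$. For every $r>0$,
\begin{equation}\label{eq:scale}
\cM(\Phi)\overset{\rm law}=r^{1+\alpha}\cM\big(\Phi(r\,\cdot)\big).
\end{equation}
The mean of $\cM$ is $(t-s)^{\alpha-1}\dd s\dd t$, the variable $\cM(\Phi)$ has
a finite fourth moment, and
\begin{equation}\label{eq:var}
\Var\cM(\Phi)=c_\alpha\iint_D\hat\Phi(s,t)^2(t-s)^{-2\alpha}\dd s\dd t .
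\end{equation}
\end{itemize}
\end{theorem}

Being non-negative and non-degenerate, $\cM$ is not Gaussian. The randomness
present on every scale is enough to drive the martingale $Z_{N,0}$ to zero,
although the critical point is not shifted.

\begin{theorem}\label{th:strong}
Assume \eqref{eq:H}. If $\beta\ge\beta_2$, then $Z_{N,0}\to0$ almost surely.
\end{theorem}

The same phenomenon occurs for directed polymers. Let $(X_n)$ be a symmetric
random walk on $\mathbb Z^d$ started at $0$, and let $p_n$ be the law of $X_n$.
Define $\xi_{n,x}$ as above from i.i.d.\ standard Gaussian variables
$\omega_{n,x}$. Let $W_N$ be the expectation of
$\prod_{n=1}^N(1+\xi_{n,X_n})$ over the walk.

\begin{theorem}\label{th:dp}
Let $A\ge1$ and $0<\eps\le c_0A^{-8}$. Suppose that for all $n\ge0$
\begin{equation}\label{eq:walk}
p_{2n}(0)\ge A^{-2}(n+1)^{-1-\eps},\qquad
\sup_xp_n(x)\le A^2(n+1)^{-1-\eps}.
\end{equation}
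Define $\beta_2>0$ by \eqref{eq:beta2}, with $\Sigma=\sum_{n\ge1}p_{2n}(0)$.
Then $W_N$ converges in $L^2$ for $\beta<\beta_2$, and $W_N\to0$ almost surely
for $\beta\ge\beta_2$.
\end{theorem}

An example is the walk on $\mathbb Z$ whose steps have characteristic function
$\exp(-|2\sin(\theta/2)|^{\gamma})$, with $\gamma=1/(1+\eps)$ and $\eps$ small.
By Fourier inversion, \eqref{eq:walk} holds with $A$ independent of $\eps\le1$.

Finally, the exponent $\alpha$ alone does not decide whether $\beta_c=\beta_2$.

\begin{proposition}\label{pr:gap}
For every $\alpha\in(0,1/2)$ there is a law $K$ satisfying \eqref{eq:K} for
which $\beta_c>\beta_2$.
\end{proposition}

\section{Study of the replicated model}\label{sec:rep}

Given independent renewals $\tau^1,\dots,\tau^p$, let
$\cN_{ab}:=|\tau^a\cap\tau^b\cap[1,\ell]|$.

\begin{proposition}\label{pr:mom}
There is an absolute constant $c_0\in(0,1/20]$ such that the following holds
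under \eqref{eq:H}. Let $p\le4$, let $1\le d\le\ell$ be integers, and let
$y_1,\dots,y_p\le-d$. If $z\le z_\ell$, then
\begin{equation}\label{eq:mom}
\bE_{y_1}\otimes\dots\otimes\bE_{y_p}
\Big[\prod_{a<b}(1+\sigma^2)^{\cN_{ab}}\Big]\le C(\ell/d)^{1/10}.
\end{equation}
\end{proposition}

\begin{proof}
In this proof $C$ is an absolute constant. Expand the product
\[
\prod_{x=1}^\ell\prod_{a<b}(1+\sigma^2\delta^a_x\delta^b_x).
\]
A term is indexed by a set of \emph{collisions} $(x,P)$, where $x\in[1,\ell]$
and $P$ is a pair of replicas. List the collisions by increasing $x$, breaking
ties by a fixed order on the pairs. The expectation of the term is a product
over the collisions. The collision $(x,P)$ contributes $\sigma^2$ and, for each
$a\in P$, a \emph{leg} $u(x-x')$. Here $x'$ is the site of the preceding
collision involving $a$, or $x'=y_a$ if there is none. Recall that $u(0)=1$.

Cut the list into maximal runs of collisions with the same pair. Say that there
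are $k$ runs, and that the $j$-th one has pair $P_j$, first site $s_j$ and last
site $e_j$. Put $e_0:=-d$ and
\[
g_j:=s_j-e_{j-1}\ge0,\qquad r_j:=e_j-s_j\ge0 .
\]
Within a run, a collision at distance $n\ge1$ from the preceding one contributes
$\sigma^2u(n)^2=zq(n)$. Summing over these collisions bounds the weight of the
$j$-th run, without the two legs entering $s_j$, by $\sigma^2v_z(r_j)$.

Both legs entering $s_j$ have length at least $g_j$. If $j\ge2$, some replica
belongs to $P_j$ and not to $P_{j-1}$, and its leg has length at least
\[
s_j-e_{j-2}=g_j+r_{j-1}+g_{j-1}.
\]
There are at most six pairs, and $u\le Aw$ with $w$ decreasing. So the left side
of \eqref{eq:mom} is at most
\begin{equation}\label{eq:chain}
1+\sum_{k\ge1}(6A^2\sigma^2)^k\sum_{g,r}w(g_1)^2
\prod_{j=2}^kw(g_j)\,w(g_j+r_{j-1}+g_{j-1})\prod_{j=1}^kv_z(r_j),
\end{equation}
where $0\le r_j\le\ell$, $0\le g_j\le2\ell$ and $g_1\ge d$.

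We need two estimates. For the first, split the sum over $r$ according to the
integer $i\ge0$ such that $2^i\le(g+r+1)/(g+1)<2^{i+1}$. By \eqref{eq:window}
and the identity $\eps+\alpha-1=-\alpha$,
\[
\sum_{r=0}^\ell v_z(r)\,w(g+r)
\le\sum_{i\ge0}8A^4\big(2^i(g+1)\big)^{-\alpha}\le CA^4(g+1)^{-\alpha}.
\]
For the second, let $\theta:=1/20$ and separate $t\le s$ from $t>s$:
\[
\sum_{t\ge0}(t+1)^{\alpha-1-\theta}(t+s+1)^{-\alpha}
\le\Big(\frac1{\alpha-\theta}+\frac1\theta\Big)(s+1)^{-\theta}.
\]
Together they give, for every $s\ge0$,
\begin{equation}\label{eq:schur}
\sum_{t\ge0}\sum_{r=0}^\ell v_z(r)\,w(t)\,w(t+r+s)\,(t+1)^{-\theta}
\le CA^4(s+1)^{-\theta}.
\end{equation}

Insert in the $k$-th term of \eqref{eq:chain} the factor
$((2\ell+1)/(g_k+1))^\theta\ge1$. The sum over $r_k$ is at most
$4A^4(\ell+1)^\eps$. Next use \eqref{eq:schur} to sum over $(g_j,r_{j-1})$ for
$j=k,k-1,\dots,2$. What remains is
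\[
\sum_{g_1\ge d}(g_1+1)^{-1-\eps-\theta}\le20\,d^{-\eps-\theta}.
\]
The $k$-th term is thus at most $(CA^6\sigma^2)^k(\ell/d)^{\eps+\theta}$. By
\eqref{eq:window} we have $CA^6\sigma^2\le4CA^8\eps$, which is at most $1/2$ if
$c_0$ is small. Since $\eps+\theta\le1/10$, the proof is complete.
\end{proof}

\begin{cor}\label{cor:four}
Assume \eqref{eq:H} and $z\le z_\ell$. In the sums below, $S\subset[1,\ell]$.
\begin{enumerate}
\item If $1\le d\le\ell$, $y\le-d$ and $|a_S|\le u(\min S-y)u(S)$, then
\[
\bbE\Big[\Big(1+\sum_Sa_S\xi_S\Big)^4\Big]\le C(\ell/d)^{1/10}.
\]
\item If $|a_S|\le\ell^{\alpha-1}u(S)$, then $\bbE[(\sum_Sa_S\xi_S)^4]\le C$.
\end{enumerate}
\end{cor}

\begin{proof}
If $a_S=u(\min S-y)u(S)$, the polynomial in (1) equals
$\bE_y[\prod_{n=1}^\ell(1+\xi_n\delta_n)]$. Its fourth moment is the left side
of \eqref{eq:mom} with $p=4$. The general case follows from \eqref{eq:compare}.
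For (2), take $y=-\ell$ and $d=\ell$, and note that
$u(\min S+\ell)\ge c\,\ell^{\alpha-1}$.
\end{proof}

\section{Disorder irrelevance: free energy lower bounds}\label{sec:irr}

Hypothesis \eqref{eq:H} is not used in this section. We divide $\mathbb Z$ into
\emph{cells} $I_j:=((j-1)\ell,j\ell]$, and we set
\[
Y:=\ell^{-1-\alpha}\sum_{1\le x\le y\le\ell}
\bE_x\Big[\delta_y\prod_{n=x}^y(1+\xi_n\delta_n)\Big].
\]
By \eqref{eq:A}, $\bbE Y\asymp1$. Expanding the product gives
\begin{equation}\label{eq:Y}
Y-\bbE Y=\sum_{S\subset[1,\ell]}a(\min S)\,u(S)\,b(\max S)\,\xi_S,
\end{equation}
where $a(x):=\ell^{-1}\sum_{n=0}^{x-1}u(n)\le C\ell^{\alpha-1}$ and
$b(y):=\ell^{-\alpha}\sum_{n=0}^{\ell-y}u(n)\le C$.

\begin{lemma}\label{lem:low}
Suppose that $\bbE[Y^p]\le C_0$ for some $p>1$. Then $\F(\beta,h)\ge c/\ell$ for
all $h\ge C\ell^{-\alpha}$, where $c$ and $C$ depend only on $K$, $p$ and $C_0$.
\end{lemma}

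\begin{proof}
Choose $c_1>0$ such that $\bbE Y\ge2c_1$ for all $\ell$. Let $Y'\le Y$ be the
contribution of the trajectories with at least $c_1\ell^\alpha$ points in
$[x,y]$. For given $x$ and $\tau$, at most $c_1\ell^\alpha$ points $y$ are
discarded. Hence $\bbE[Y-Y']\le c_1$, and $\bbE Y'\ge c_1$. By H\"older's
inequality, $p_1:=\bbP(Y'\ge c_1/2)\ge c$.

Call a cell good if the corresponding translate of $Y'$ is at least $c_1/2$. Let
$j_1<j_2<\dots$ be the positive indices of the good cells, and let $j_0:=0$. For
$N=j_n\ell$, keep only the trajectories that visit exactly the good cells of
$[1,N]$, with at least $c_1\ell^\alpha$ points in each. The jump into $I_{j_k}$
has length at most $2(j_k-j_{k-1})\ell$, and $K(m)\ge c\,m^{-1-\alpha}$ for all
$m$. Therefore, for $h\ge0$,
\[
Z_{N,h}\ge\bar K(\ell)\prod_{k=1}^n
\Big(c\,(j_k-j_{k-1})^{-1-\alpha}\,e^{c_1h\ell^\alpha}\Big).
\]
The gaps $j_k-j_{k-1}$ are i.i.d.\ with mean $1/p_1\le C$. The law of large
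numbers gives $\F(\beta,h)\ge(p_1/\ell)(c_1h\ell^\alpha-C)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:F} and of the upper bound in \eqref{eq:shift}]
If $z\le z_\ell$, then \eqref{eq:Y}, \eqref{eq:L2} and \eqref{eq:window} give
\[
\Var Y\le C\ell^{2\alpha-2}\cdot\ell\cdot\ell^\eps=C .
\]
For $\beta\le\beta_2+1$ we have $z-1\le C(\beta-\beta_2)_+$. So $z\le z_\ell$
holds as soon as $(\beta-\beta_2)_+\le c\,\ell^{-\eps}$.

Given $h\in(0,1]$, take $\ell=\lceil(C/h)^{1/\alpha}\rceil$, with $C\ge1$ as in
Lemma~\ref{lem:low}. If $h\ge C'(\beta-\beta_2)_+^{\alpha/\eps}$ with $C'$
large, then $z\le z_\ell$, and the lemma yields
$\F(\beta,h)\ge c\,h^{1/\alpha}$. This proves the upper bound in
\eqref{eq:shift}, and shows that $h_c(\beta)=0$ for $\beta\le\beta_2$. The upper
bound in \eqref{eq:F} follows from $\F(\beta,h)\le\F(0,h)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:gap}]
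We use a moment of order $p<2$, as in \cite{ED}. Start from any renewal
satisfying \eqref{eq:K}, and keep each point other than the first independently
with probability $\varrho$. The new inter-arrival law is
$\sum_{k\ge1}\varrho(1-\varrho)^{k-1}K^{*k}$. It is asymptotic to $K/\varrho$,
because $K^{*k}(n)\sim kK(n)$ and $K^{*k}(n)\le k^CK(n)$
\cite[Appendix A]{G1}. For $n\ge1$, the function $u(n)$ is multiplied by
$\varrho$.

Fix $p\in(1/(1-\alpha),2)$, and note that
$\bbE|\xi_1|^p\le2e^{p(p-1)\beta^2/2}$. For the thinned renewal we have
$e^{\beta_2^2}=O(\varrho^{-2})$. So at $\beta=\beta_2$
\[
\lambda:=2\,\bbE|\xi_1|^p\sum_{n\ge1}u(n)^p=O\big(\varrho^{p(2-p)}\big).
\]
We can thus fix $\varrho$ and $\beta>\beta_2$ such that $\lambda<1$.

Write \eqref{eq:Y} as $\sum_yb(y)\xi_yD_y$, where
\[
D_y=a(y)+\sum_{1\le x<y}u(y-x)\xi_xD_x .
\]
For a constant $a$ and martingale differences $\eta_i$, the von Bahr--Esseen
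inequality \cite{vBE} reads
$\bbE|a+\sum_i\eta_i|^p\le|a|^p+2\sum_i\bbE|\eta_i|^p$. It gives first
$\max_y\bbE|D_y|^p\le C\ell^{p(\alpha-1)}/(1-\lambda)$, and then
$\bbE|Y-\bbE Y|^p\le C\ell^{1-p(1-\alpha)}\le C$. Lemma~\ref{lem:low} applies
for every $\ell$, so $h_c(\beta)=0$.
\end{proof}

\section{Disorder relevance: critical point shift lower bound}\label{sec:rel}

In this section we assume \eqref{eq:H} and $\beta>\beta_2$. Put
$\Delta:=\beta^2-\beta_2^2$, and write
\[
\beta\omega_n=\beta_2\,\omega_n'+\sqrt\Delta\,\omega_n''
\]
with $\omega'_n,\omega''_n$ i.i.d.\ standard Gaussian variables. The word
environment now refers to the pair $(\omega',\omega'')$.

\subsection{Change of measure}
Let $\tP_y$ be the following joint law of $\tau$ and the environment. The
renewal has law $\bP_y$. Given $\tau$, the variables $\omega'_n$ and
$\omega''_n$ with $n>y$ are shifted by $\beta_2\delta_n$ and
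$\sqrt\Delta\,\delta_n$ respectively. If $f\ge0$ depends on $\tau$ and on the
environment in $(y,N]$, then
\begin{equation}\label{eq:CM}
\bbE\,\bE_y\Big[f\prod_{y<n\le N}(1+\xi_n\delta_n)\Big]=\tE_y[f].
\end{equation}
Let $T\in\tau$ be a stopping time. Under $\tP_y$, given $\tau$ and the
environment up to $T$, their continuation has law $\tP_T$. We call this the
renewal property.

The next statement provides an event that detects the renewal with a
probability bounded below, and that is arbitrarily unlikely under $\bbP$.

\begin{proposition}\label{pr:test}
For every $\ell\ge1$ there is an event $E$, depending only on the environment in
$[1,\ell]$, such that
\[
\bbP(E)\le\frac C{\Delta\,\ell^\eps}\qquad\text{and}\qquad
\tP_y(E)\ge c\quad\text{for all }y\in[-2\ell,-\ell].
\]
\end{proposition}

\begin{proof}
Define the contact profile of the critical part of the disorder, and its
pairing with the excess:
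\[
\varphi(x):=\bE_{-\ell}\Big[\delta_x\prod_{n=1}^\ell
e^{(\beta_2\omega_n'-\beta_2^2/2)\delta_n}\Big],\qquad
H:=\sum_{x=1}^\ell\varphi(x)\,\omega_x''.
\]
Under $\tP_y$, set also $Q:=\sum_{x=1}^\ell\delta_x\varphi(x)$. Integrating over
$\omega'$ gives
\begin{align*}
\bbE[H^2]&=\bE_{-\ell}^{\otimes2}
\big[\cN_{12}(1+\sigma_2^2)^{\cN_{12}}\big],\\
\tE_y[Q]&=\bE_y\otimes\bE_{-\ell}
\big[\cN_{12}(1+\sigma_2^2)^{\cN_{12}}\big],\\
\tE_y[Q^2]&=\bE_y\otimes\bE_{-\ell}^{\otimes2}
\big[\cN_{12}\,\cN_{13}(1+\sigma_2^2)^{\cN_{12}+\cN_{13}+\cN_{23}}\big].
\end{align*}
Define $t$ by $e^t=(1+z_\ell\sigma_2^2)/(1+\sigma_2^2)$, so that
$t\ge c\,\ell^{-\eps}$. Bound $\cN_{ab}$ by $e^{t\cN_{ab}}/t$, and apply
Proposition~\ref{pr:mom} with $z=z_\ell$ and $d=\ell$. This gives
\begin{equation}\label{eq:up}
\bbE[H^2]\le C\ell^\eps,\qquad\tE_y[Q^2]\le C\ell^{2\eps}.
\end{equation}

For a lower bound on $\tE_y[Q]$, we use
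\[
\cN_{12}(1+\sigma_2^2)^{\cN_{12}}\ge
\sum_{S\subset\tau^1\cap\tau^2\cap[1,\ell]}|S|\,\sigma_2^{2|S|}.
\]
Let $0=\rho_0<\rho_1<\cdots$ be a renewal with inter-arrival law $q$.
Decomposing according to $x=\min S$ and $k=|S|$, we get
\[
\tE_y[Q]\ge\sigma_2^2\sum_{x=1}^\ell u(x-y)\,u(x+\ell)
\sum_{k\ge1}k\,\mathrm P(\rho_{k-1}\le\ell-x).
\]
The inner sum equals $\mathrm E[n(n+1)/2]$, where $n=|\rho\cap[0,\ell-x]|$. It is
therefore at least $V(\ell-x)^2/2$. Keeping only $x\le\lceil\ell/2\rceil$, we
find a constant $c_2>0$ such that
\begin{equation}\label{eq:low}
\tE_y[Q]\ge c\,\ell^{2\alpha-2}\cdot\ell\cdot\ell^{2\eps}\ge2c_2\ell^\eps .
\end{equation}
By \eqref{eq:up}, \eqref{eq:low} and the Paley--Zygmund inequality,
$\tP_y(Q\ge c_2\ell^\eps)\ge c$.

Now take $E:=\{H\ge c_2\sqrt\Delta\,\ell^\eps\}$. The bound on $\bbP(E)$ follows
from \eqref{eq:up} and Chebyshev's inequality. Under $\tP_y$, given $\tau$ and
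$\omega'$, the variable $H$ is Gaussian with mean $\sqrt\Delta\,Q$. Hence
$\tP_y(E)\ge\frac12\tP_y(Q\ge c_2\ell^\eps)\ge c$.
\end{proof}

We now repeat the test. Let $E_j$ be the translate of $E$ to the cell $I_j$.
Given $M\in\mathbb N$, let $G_y$ be the event that no $E_j$ with
$I_j\subset(y,y+M\ell]$ occurs.

\begin{lemma}\label{lem:amp}
For every $\eta>0$ there is an $M$, depending only on $\eta$ and $K$, such that
$\tP_y(G_y)\le\eta$ for all $y$ and $\ell$.
\end{lemma}

\begin{proof}
Let $T_0:=y$. If $T_k\in I_j$, call the $k$-th trial successful when $E_{j+2}$
occurs, and let $T_{k+1}$ be the first point of $\tau$ to the right of
$I_{j+2}$. The outcome is known at time $T_{k+1}$. By the renewal property and
Proposition~\ref{pr:test}, each trial succeeds with conditional probability at
least $c$.

Decomposing according to the point of $\tau$ that precedes $T_{k+1}$, we have
\[
\bP_y(T_{k+1}-T_k>3\ell+n)\le\sum_{m=0}^{3\ell}u(m)\,\bar K(n)
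\le C(\ell/n)^\alpha .
\]
If $T_r\le y+M\ell$, the cells of the first $r$ trials lie in $(y,y+M\ell]$.
Thus, for $M>3r$,
\[
\tP_y(G_y)\le(1-c)^r+Cr\,(M/r-3)^{-\alpha}.
\]
Choose first $r$ and then $M$.
\end{proof}

\subsection{Fractional moments and coarse graining}
We prove the lower bound in \eqref{eq:shift}. Since $h_c$ is non-decreasing,
this will complete the proof of Theorem~\ref{th:main}. We may assume
$\beta\le\beta_2+1$, so that $\Delta\asymp\beta-\beta_2$.

Let $\eta\in(0,1/2)$ be a constant, chosen at the end, and let $M$ be given by
Lemma~\ref{lem:amp}. By Proposition~\ref{pr:test} we can choose $\ell$ with
\begin{equation}\label{eq:ell}
\eta^{-9}M\,\bbP(E)\le1,\qquad\ell\le C_\eta\,\Delta^{-1/\eps}.
\end{equation}
Put $L:=M\ell$. The variable $|\tau\cap[0,L]|$ is dominated by a geometric
variable of parameter $\bar K(L)\ge cL^{-\alpha}$. So there is a constant
$c_3>0$ such that
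\begin{equation}\label{eq:h}
\bE\big[e^{20h|\tau\cap[0,L]|}\big]\le2\qquad\text{for }h:=c_3L^{-\alpha}.
\end{equation}
We show that $\F(\beta,h)=0$. This suffices, because
$h\ge c_\eta\Delta^{\alpha/\eps}$.

Consider the blocks $B_i:=((i-1)L,iL]$ and take $N=mL$. Let
$\cV\subset\{1,\dots,m\}$ be the set of indices of the blocks visited by $\tau$.
Let $Z^\cJ$ be the contribution of $\{\cV=\cJ\}$ to $Z_{N,h}$. Then
$Z^\emptyset\le1$ and
\[
\bbE\big[Z_{N,h}^{9/10}\big]\le\sum_\cJ\bbE\big[(Z^\cJ)^{9/10}\big].
\]
Set $g_i:=\eta$ if some $E_j$ with $I_j\subset B_i$ occurs, and $g_i:=1$
otherwise. For $\cJ=\{i_1<\dots<i_n\}$, let $g_\cJ$ be the product of the $g_i$
over $i\in(\cJ\cup(\cJ+1))\cap[1,m]$. The $g_i$ are independent, and
$\bbE[g_i^{-9}]\le2$ by \eqref{eq:ell}. H\"older's inequality gives
\[
\bbE\big[(Z^\cJ)^{9/10}\big]\le\bbE[g_\cJ^{-9}]^{1/10}\,
\bbE[g_\cJ Z^\cJ]^{9/10}\le2^n\,\bbE[g_\cJ Z^\cJ]^{9/10}.
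\]
By \eqref{eq:CM}, H\"older's inequality again, and $g_\cJ^{20}\le g_\cJ$,
\begin{equation}\label{eq:three}
\bbE[g_\cJ Z^\cJ]\le\bP(\cV=\cJ)^{\frac9{10}}\;
\bE\big[\ind_{\{\cV=\cJ\}}e^{20h|\tau\cap[1,N]|}\big]^{\frac1{20}}\;
\tE_0\big[\ind_{\{\cV=\cJ\}}g_\cJ\big]^{\frac1{20}}.
\end{equation}
We bound each factor by the renewal property, applied at the first point of
$\tau$ in the blocks of $\cJ$.

\emph{First factor.} Start from any point of $B_i$. For $d\ge2$, the next
visited block is $B_{i+d}$ with probability at most
\[
\sum_{r=0}^Lu(r)\cdot L\cdot\max_{s>(d-1)L}K(s)\le Cd^{-1-\alpha}.
\]
The final bound is trivially true for $d=1$. Hence, with $i_0:=0$,
\[
\bP(\cV=\cJ)\le\prod_{k=1}^nC(i_k-i_{k-1})^{-1-\alpha}.
\]

\emph{Second factor.} The integrand is at most
$\prod_{i\in\cJ}\ind_{\{\tau\cap B_i\ne\emptyset\}}e^{20h|\tau\cap B_i|}$. By
\eqref{eq:h}, its expectation is at most $2^n$.

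\emph{Third factor.} Choose $\cJ'\subset\cJ\setminus\{m\}$ with no two
consecutive elements and with $|\cJ'|\ge(n-1)/2$. The integrand is at most
$\prod_{i\in\cJ'}\ind_{\{\tau\cap B_i\ne\emptyset\}}g_ig_{i+1}$. Let $y$ be the
first point of $\tau$ in $B_i$. Then $(y,y+L]\subset B_i\cup B_{i+1}$, so
$g_ig_{i+1}\le\eta+\ind_{G_y}$. By Lemma~\ref{lem:amp}, the conditional mean of
$g_ig_{i+1}$ is at most $2\eta$. The expectation is therefore at most
$(2\eta)^{(n-1)/2}$.

Collecting these bounds, with $C$ independent of $\eta$,
\[
\bbE\big[Z_{N,h}^{9/10}\big]\le1+\sum_{n\ge1}(2\eta)^{\frac{9(n-1)}{400}}
\Big(C\sum_{d\ge1}d^{-\frac{81}{100}(1+\alpha)}\Big)^n .
\]
The sum over $d$ converges, since $\alpha\ge2/5$. If $\eta$ is small enough, the
right side is finite, and it does not depend on $m$. By Jensen's inequality,
$\F(\beta,h)=0$.\qed

\section{The scaling limit}\label{sec:limit}

We prove Theorem~\ref{th:limit}. In this section constants may also depend on
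$\Phi$. For $R\in\mathbb N$,
\begin{equation}\label{eq:R}
\cM_\ell(\Phi)=R^{1+\alpha}\cM_{R\ell}\big(\Phi(R\,\cdot)\big).
\end{equation}
So we may assume that $\Phi$ is supported in $(0,1)^2$. We have
$\bbE\cM_\ell(\Phi)\to\iint_D\Phi(s,t)(t-s)^{\alpha-1}\dd s\dd t$, and
\begin{equation}\label{eq:X}
X_\ell:=\cM_\ell(\Phi)-\bbE\cM_\ell(\Phi)=c_u\ell^{\alpha-1}
\sum_{S\subset[1,\ell]}\Phi_\ell(\min S,\max S)\,u(S)\,\xi_S,
\end{equation}
where
\[
\Phi_\ell(x,y):=c_u^{-2}\ell^{-2\alpha}\sum_{0<x'<x}\ \sum_{y'>y}
\Phi\Big(\frac{x'}\ell,\frac{y'}\ell\Big)u(x-x')\,u(y'-y).
\]
The functions $\Phi_\ell$ are uniformly bounded, and
$\Phi_\ell(\lceil s\ell\rceil,\lceil t\ell\rceil)\to\hat\Phi(s,t)$.

\subsection{The case $\beta\ne\beta_2$}
If $\beta<\beta_2$, then $\sum_rv_z(r)=1/(1-z)$. By \eqref{eq:L2},
$\bbE[X_\ell^2]\le C\ell^{2\alpha-1}/(1-z)\to0$.

Let $\beta>\beta_2$. We write $N$ for the scale, keeping $\ell$ for the size of
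the cells. Take $\Phi\ge0$ supported in $\{t-s>a\}$, with $a>0$. Given $\eta$,
let $M$ be as in Lemma~\ref{lem:amp} and put $\ell:=\lfloor aN/M\rfloor$. Let
$\mathcal E$ be the union of the events $E_j$ with $I_j\subset[1,N]$. Their
number is bounded, so $\bbP(\mathcal E)\to0$ as $N\to\infty$ by
Proposition~\ref{pr:test}.

If $\Phi(x/N,y/N)\ne0$, then $(x,x+M\ell]\subset(x,y)$. So \eqref{eq:CM} gives
\[
\bbE[Z^{\rm c}_{x,y}\ind_{\mathcal E^c}]\le\tE_x[\delta_y\ind_{G_x}].
\]
Sum over $y$, and use the Cauchy--Schwarz inequality together with the bound
$\bE[|\tau\cap[0,N]|^2]\le CN^{2\alpha}$. Summing then over $x$, we get
$\bbE[\cM_N(\Phi)\ind_{\mathcal E^c}]\le C\sqrt\eta$. As $\eta$ is arbitrary,
$\cM_N(\Phi)\to0$ in probability.

\subsection{The case $\beta=\beta_2$}
By Corollary~\ref{cor:four}(2), $\sup_\ell\bbE[X_\ell^4]<\infty$. By
\eqref{eq:L2} and \eqref{eq:v}, $\bbE[X_\ell^2]$ converges to the right side of
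\eqref{eq:var}.

It therefore suffices to prove that $X_\ell$ converges in law, to a limit that
depends only on $\alpha$ and $\Phi$. Indeed, the measures $\cM_\ell$ are tight
because their means converge, and the law of a random measure is determined by
the laws of its integrals. The moment statements follow by uniform
integrability. Finally, \eqref{eq:R} gives \eqref{eq:scale} for integer $r$,
hence for rational $r$, and by continuity for all $r$.

Fix an integer $m\ge2$ and put $\gamma:=m^{-11/10}$. We take $\ell$ large
depending on $m$; the constants $C$ do not depend on $m$. For $1\le i\le m$ let
\[
J_i:=\Big\{x\in\mathbb N:\ \frac{i-1}m+\gamma<\frac x\ell\le\frac im\Big\}.
\]
The rest of $[1,\ell]$ consists of $m$ \emph{corridors}, each with at most
$2\gamma\ell$ sites.

\medskip
\emph{Step 1: removing the corridors.} Let $X_\ell^m$ be the sum \eqref{eq:X}
restricted to $S\subset\bigcup_iJ_i$. Let $I$ be a corridor, and write
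$\bar q(n):=\sum_{r>n}q(r)$. Decompose a set $S$ that meets $I$ according to its
first point $x$ in $I$, and to its preceding point if there is one. By
Lemma~\ref{lem:two},
\begin{align*}
\sum_{S\subset[1,\ell]:\,S\cap I\ne\emptyset}u(S)^2\sigma_2^{2|S|}
&\le\sigma_2^2\sum_{x\in I}\big(1+\bar q(x-\min I)V(\ell)\big)V(\ell)\\
&\le C\ell^{2\eps}|I|^{1-\eps}.
\end{align*}
Since $2\alpha-2=-1-\eps$ and $\eps\le1/20$, orthogonality gives
\begin{equation}\label{eq:step1}
\bbE[(X_\ell-X_\ell^m)^2]\le Cm\gamma^{1-\eps}\le Cm^{-1/25}.
\end{equation}

\emph{Step 2: replacing the blocks by Gaussian variables.} For $x\le y$ in the
same $J_i$, let
\[
\cZ(x,y):=\sum_{S:\,\min S=x,\ \max S=y}u(S)\,\xi_S .
\]
These variables are centered and orthogonal, with variance $\sigma_2^2v(y-x)$.
The families attached to different $J_i$ are independent. We have
\begin{equation}\label{eq:multi}
X_\ell^m=c_u\ell^{\alpha-1}\sum_{k=1}^m\ \sum_{i_1<\dots<i_k}\
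\sum_{x_j\le y_j\text{ in }J_{i_j}}\!\!\Phi_\ell(x_1,y_k)
\prod_{j=1}^k\cZ(x_j,y_j)\prod_{j=2}^ku(x_j-y_{j-1}).
\end{equation}
Let $\cG(x,y)$ be independent centered Gaussian variables with the same
variances, independent of $\omega$. Let $\hat X_\ell^m$ be \eqref{eq:multi} with
$\cG$ in place of $\cZ$. We first check that for $p\le4$
\begin{equation}\label{eq:wick}
0\le\bbE\Big[\prod_{a=1}^p\cG(x_a,y_a)\Big]\le
\bbE\Big[\prod_{a=1}^p\cZ(x_a,y_a)\Big].
\end{equation}
For $p\le3$ this follows from \eqref{eq:pos}. For $p=4$, by Wick's formula, it
is enough to show that
\[
\sum_{\text{pairings }\{a,b\},\{a',b'\}}\bbE[\xi_{S_a}\xi_{S_b}]\,
\bbE[\xi_{S_{a'}}\xi_{S_{b'}}]\le\bbE[\xi_{S_1}\xi_{S_2}\xi_{S_3}\xi_{S_4}].
\]
If the four sets are not all equal, at most one pairing contributes, and we use
$\bbE[\xi_n^4]\ge\sigma^4$. If they are all equal, we use
$\bbE[\xi_n^4]\ge3\sigma^4$.

Replace $\cZ$ by $\cG$ in $J_1,J_2,\dots,J_m$ successively. At the $i$-th step,
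\eqref{eq:multi} is an affine function of the variables of $J_i$, with
coefficients independent of them. Denote its linear part by $\Lambda_i$. Let $f$
be bounded, with three bounded derivatives. In the Taylor expansion of $f$ in
$\Lambda_i$, the terms of order at most two have the same mean before and after
the replacement. So the $i$-th step changes the mean of $f$ by at most
$\|f'''\|_\infty\max\bbE|\Lambda_i|^3$, where the maximum is over the two
versions of $\Lambda_i$.

Expand $\bbE[\Lambda_i^4]$ and factorize over the blocks. By \eqref{eq:wick}, it
can only increase if we replace every $\cG$ by $\cZ$, and $\Phi_\ell$ by
$\sup|\Phi_\ell|$. Thus, for both versions,
\[
\bbE[\Lambda_i^4]\le C\ell^{4(\alpha-1)}\,\bbE\Big[\Big(
\sum_{x\le y\text{ in }J_i}R^-(x)\,\cZ(x,y)\,R^+(y)\Big)^4\Big].
\]
Here
\[
R^+(y):=1+\sum_{S\subset J_{i+1}\cup\dots\cup J_m}u(\min S-y)\,u(S)\,\xi_S,
\]
and $R^-(x)$ is the mirror image expression on $J_1\cup\dots\cup J_{i-1}$.

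Thanks to the corridors, Corollary~\ref{cor:four}(1) applies to $R^\pm$, after a
translation or a reflection, with $d=\lceil\gamma\ell/2\rceil$. It bounds their
fourth moments by $C\gamma^{-1/10}$. The families $R^-$, $\cZ$ and $R^+$ are
independent, and the joint moments of $\cZ$ are non-negative. Hence H\"older's
inequality, and Corollary~\ref{cor:four}(2) on the interval $J_i$, give
\begin{align*}
\bbE[\Lambda_i^4]&\le C\ell^{4(\alpha-1)}\gamma^{-1/5}\,
\bbE\Big[\Big(\sum_{S\subset J_i}u(S)\xi_S\Big)^4\Big]\\
&\le C\gamma^{-1/5}m^{-4(1-\alpha)}\le Cm^{-16/9}.
\end{align*}
Therefore $\bbE|\Lambda_i|^3\le Cm^{-4/3}$. Summing over $i$,
\begin{equation}\label{eq:step2}
\big|\bbE f(X_\ell^m)-\bbE f(\hat X_\ell^m)\big|\le C\|f'''\|_\infty\,m^{-1/3}.
\end{equation}

\emph{Step 3: the Gaussian polynomial converges.} Let $\mathcal W$ be a white
noise on $\mathbb R^2$, and realize
\[
\cG(x,y)=\sigma_2\sqrt{v(y-x)}\;\ell\;\mathcal W\Big(
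\big(\tfrac{x-1}\ell,\tfrac x\ell\big]\times
\big(\tfrac{y-1}\ell,\tfrac y\ell\big]\Big).
\]
Then $\hat X_\ell^m$ is a finite sum, over $i_1<\dots<i_k$, of multiple Wiener
integrals. With $x_j=\lceil s_j\ell\rceil$ and $y_j=\lceil t_j\ell\rceil$, the
kernel is
\[
\Phi_\ell(x_1,y_k)\prod_{j=1}^k
\Big(c_u\sigma_2\,\ell^\alpha\sqrt{v(y_j-x_j)}\Big)
\prod_{j=2}^k\frac{u(x_j-y_{j-1})}{c_u\ell^{\alpha-1}}
\]
when $x_j\le y_j$ belong to $J_{i_j}$ for all $j$, and it is zero otherwise. By
\eqref{eq:v}, it converges almost everywhere to
\[
\hat\Phi(s_1,t_k)\prod_{j=1}^k\sqrt{c_\alpha}\,(t_j-s_j)^{-\alpha}
\prod_{j=2}^k(s_j-t_{j-1})^{\alpha-1},
\]
restricted to $(i_j-1)/m+\gamma<s_j<t_j\le i_j/m$. The kernels are supported in
the unit cube and bounded by $C_m\prod_j|t_j-s_j|^{-\alpha}$. This bound is
square integrable, because $\alpha<1/2$. So $\hat X_\ell^m$ converges in $L^2$
to a variable $\hat X^m$, whose law depends only on $\alpha$, $\Phi$ and $m$.

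\medskip
Combining this with \eqref{eq:step1} and \eqref{eq:step2}, we get
\[
\lim_{m\to\infty}\limsup_{\ell\to\infty}
\big|\bbE f(X_\ell)-\bbE f(\hat X^m)\big|=0 .
\]
Hence $\bbE f(X_\ell)$ and $\bbE f(\hat X^m)$ converge to a common limit. Since
$(X_\ell)$ is tight, it converges in law, and the limit depends only on $\alpha$
and $\Phi$.\qed

\section{Strong disorder at the threshold}\label{sec:strong}

We use twice the following consequence of H\"older's inequality:
\begin{equation}\label{eq:L1}
\bbE|U|\ge\bbE[U^2]^{3/2}\big/\bbE[U^4]^{1/2}.
\end{equation}
In both models the partition function is a non-negative martingale. The mean of
its square root is non-increasing in $\beta$, by Jensen's inequality. To show
that it tends to zero for $\beta\ge\beta_2$, it is thus enough to take
$\beta=\beta_2$.

\subsection{Proof of Theorem \ref{th:strong}}
Let $Z^x_n:=\bE_x[\prod_{j=x+1}^{x+n}(1+\xi_j\delta_j)]$, and let $Z^x_\infty$
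be its almost sure limit. Suppose that $\mu:=\bbE Z^0_\infty>0$. Let $T$ be the
first point of $\tau$ after $N$. By the renewal property and Fatou's lemma,
\[
Z^0_\infty\ge\sum_{x>N}\bE\Big[\ind_{\{T=x\}}
\prod_{j=1}^x(1+\xi_j\delta_j)\Big]Z^x_\infty .
\]
Hence $\bbE[Z^0_\infty\mid\omega_1,\dots,\omega_N]\ge\mu Z^0_N$. So the
martingale is uniformly integrable, and it converges in $L^1$.

Consider $U_\ell:=\ell^{-1}\sum_{x=0}^{\ell-1}Z^x_{\ell-x}-1$. For fixed $k$,
the average $\ell^{-1}\sum_{x=0}^{\ell-1}Z^x_k$ tends to $1$ in $L^1$ by the
ergodic theorem. Therefore
\[
\limsup_{\ell\to\infty}\bbE|U_\ell|\le\sup_{n\ge k}\bbE|Z^0_n-Z^0_k|,
\]
and the right side tends to $0$ as $k\to\infty$.

On the other hand, the coefficient of $\xi_S$ in $U_\ell$ is
$u(S)\,\ell^{-1}\sum_{n=1}^{\min S}u(n)$. It is at most $C\ell^{\alpha-1}u(S)$,
and it is at least $c\,\ell^{\alpha-1}u(S)$ when $\min S\in[\ell/4,\ell/2]$. So
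$\bbE[U_\ell^4]\le C$ by Corollary~\ref{cor:four}(2). By \eqref{eq:L2}, for
large $\ell$,
\[
\bbE[U_\ell^2]\ge c\,\ell^{2\alpha-1}V(\ell/2)\ge c .
\]
This contradicts \eqref{eq:L1}. Hence $\mu=0$.\qed

\subsection{Proof of Theorem \ref{th:dp}}
Put $\alpha:=(1-\eps)/2$, so that $w(n)^2=(n+1)^{-1-\eps}$. Define $q$, $v_z$
and $V$ from $p_{2n}(0)$ in place of $u(n)^2$. Lemma~\ref{lem:two} applies, so
\eqref{eq:window} remains valid. Two independent walks at the same site meet
again $n$ steps later with probability $p_{2n}(0)$. This gives
$\sup_N\bbE[W_N^2]=1/(1-z)$ for $\beta<\beta_2$.

Let $\beta=\beta_2$. Denote by $W_n^x$ the partition function of the walk
started at $x$, and set
\[
\bar W_{\ell,n}:=\sum_xp_\ell(x)W_n^x .
\]
This is the partition function, on the times $[1,n]$, of a walk started at the
origin at time $-\ell$. Its variance is
\begin{equation}\label{eq:varW}
\Var\bar W_{\ell,n}=\sigma_2^2\sum_{j=1}^np_{2(\ell+j)}(0)\,V(n-j).
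\end{equation}
For $n=\ell$, this is at least $c>0$. For fixed $n$, it tends to $0$ as
$\ell\to\infty$.

The fourth moment of $\bar W_{\ell,\ell}$ is the expectation, over four
independent walks, of
\[
\prod_{n=1}^\ell\prod_{a<b}\big(1+\sigma_2^2\ind_{\{X_n^a=X_n^b\}}\big).
\]
Expand it in collisions and runs as in Proposition~\ref{pr:mom}, with $d=\ell$.
We bound the probability of a list of collisions by removing them one at a time,
starting from the last.

A collision that comes $n$ steps after another one of the same run has
conditional probability $p_{2n}(0)$. For the first collision of the run $j\ge2$,
pick $a\in P_j\setminus P_{j-1}$. Condition on the other walks, and on $X^a$ up
to time $e_{j-2}$. This determines whether all the earlier collisions occur. The
new collision then has probability at most
\[
\sup_xp_{s_j-e_{j-2}}(x)\le A^2w(g_j+r_{j-1}+g_{j-1})^2
\le A^2w(g_j)\,w(g_j+r_{j-1}+g_{j-1}).
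\]
The very first collision has probability at most $A^2w(g_1)^2$. So the fourth
moment is bounded by \eqref{eq:chain}, hence by a constant. By \eqref{eq:L1},
\begin{equation}\label{eq:contra}
\inf_\ell\bbE|\bar W_{\ell,\ell}-1|>0 .
\end{equation}

Suppose that the limit $W_\infty$ has mean $\mu>0$. As above, the Markov
property and Fatou's lemma show that the conditional mean of $W_\infty$, given
the environment up to time $N$, is at least $\mu W_N$. So $W_N$ converges in
$L^1$. Now
\[
\bbE|\bar W_{\ell,\ell}-1|\le\bbE|W_\ell-W_n|+(\Var\bar W_{\ell,n})^{1/2}.
\]
By \eqref{eq:varW}, the right side tends to $0$ when $\ell\to\infty$ and then
$n\to\infty$. This contradicts \eqref{eq:contra}.\qed

\appendix

\section{Pure model estimates}

\begin{lemma}\label{lem:two}
Let $\eps\in(0,1)$, and suppose that $A^{-2}\le(n+1)^{1+\eps}a_n\le A^2$ for all
$n\ge1$. Put $\Sigma=\sum_{n\ge1}a_n$, $q=a/\Sigma$ and
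$\bar q(m)=\sum_{n>m}q(n)$. Then
\[
\Sigma\ge\frac1{2A^2\eps},\qquad
\frac1{2A^4}\le(m+1)^\eps\,\bar q(m)\le2A^4,\qquad
V(m)\ge\frac{1-\eps}{2A^4}(m+1)^\eps .
\]
Moreover, \eqref{eq:window} holds whenever $z=\sigma^2\Sigma\le z_\ell$.
\end{lemma}

\begin{proof}
Comparison with an integral gives
\[
\frac{(m+1)^{-\eps}}{2\eps}\le\sum_{n>m}(n+1)^{-1-\eps}
\le\frac{(m+1)^{-\eps}}\eps .
\]
This proves the bounds on $\Sigma$ and $\bar q$. The bound on $\sigma^2$ follows,
since $z_\ell\le2$. Summing the identity $\sum_{r\le n}v(r)\bar q(n-r)=1$ over
$n\le m$ gives $m+1\le V(m)\sum_{n\le m}\bar q(n)$, whence the lower bound on
$V$.

Finally, let $m\le\ell$ and $z\le z_\ell$. Then $z\le1+\bar q(m)/2$. A sum of $k$
jumps can be at most $m$ only if each jump is, so
\[
\sum_{r\le m}v_z(r)\le\sum_{k\ge0}z^k(1-\bar q(m))^k\le\frac2{\bar q(m)}
\le4A^4(m+1)^\eps .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ex}
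For the two families of laws in Section~\ref{sec:results}, $A$ is bounded
uniformly in $\alpha\in[1/4,1/2)$. For the second family, $\beta_2^2$ equals the
right side of \eqref{eq:closed}.
\end{lemma}

\begin{proof}
For the pure power law, the sequence $\bar K$ is log-convex, and
$\bar K(n)\asymp(n+1)^{-\alpha}$ uniformly in $\alpha$. By Kaluza's theorem
\cite{Kaluza}, the series
\[
(1-s)\sum_nu(n)s^n=1\Big/\sum_n\bar K(n)s^n
\]
has non-positive coefficients after the first. Thus $u$ is non-increasing. The
identity $\sum_{m\le N}u(m)\bar K(N-m)=1$ then gives
$u(N)\le C(N+1)^{\alpha-1}$. Now take $N=Rn$ in the same identity, with $R$ a
large absolute constant. The terms with $m<n$ contribute at most
$CR^{-\alpha}\le1/2$. The others contribute at most $Cu(n)(Rn)^{1-\alpha}$.
Hence $u(n)\ge c\,n^{\alpha-1}$.

For the second family, $u(n)=\Gamma(n+\alpha)/(\Gamma(\alpha)\,n!)$. The
sequence $(n+1)^{1-\alpha}u(n)$ decreases from $1$ to $1/\Gamma(\alpha)$, so
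$A=\Gamma(\alpha)$. Gauss's summation formula gives
$1+\Sigma=\Gamma(1-2\alpha)/\Gamma(1-\alpha)^2$.
\end{proof}

\end{document}
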